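\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{para}[subsection]{}
\newenvironment{pf}{\proof[\proofname]}{\endproof}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\van}{\mathrm{van}}
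\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{The weight-monodromy conjecture for one-parameter families of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be an odd prime. We prove the weight-monodromy conjecture for the cohomology of a curve over a $p$-adic field with coefficients in any tensor power of $H^1$ of any family of abelian varieties. Nothing is assumed about the reduction. A class of wrong weight defines a subharmonic function on the dual graph of the curve, and the maximum principle kills it. The positivity needed for this comes from a theorem over finite fields: intersection numbers of motivated cycles are rational and satisfy the weak Hodge--Riemann inequality.
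\end{abstract}

\section*{Contents}

\noindent Introduction

\noindent \S\ref{s:WM}. Weight-monodromy conjecture over a curve

\noindent \S\ref{s:mot}. Motivated cycles

\noindent \S\ref{s:disc}. Discriminants

\noindent \S\ref{s:rat}. Rationality

\noindent \S\ref{s:log}. Rational classes at log points

\noindent \S\ref{s:max}. The maximum principle

\noindent \S\ref{s:Ex}. Examples

\noindent References

\section*{Introduction}

Let $K$ be a finite extension of $\Q_p$ and let $\ell\neq p$. For a projective smooth variety $V$ over $K$, Deligne's weight-monodromy conjecture predicts that the monodromy operator on $H^m(V_{\bar K},\Q_\ell)$ has the hard Lefschetz property with respect to the Frobenius weights.

It would follow from strong conjectures about cycles on the special fiber. M.\ Saito \cite{SaM} deduces it from the standard conjectures, and Kato, Nakayama and Usui \cite{KNU} deduce it from their log Tate conjecture and the semisimplicity of Frobenius. The principal unconditional cases are abelian varieties \cite{SGA7}, surfaces \cite{RZ}, certain threefolds and $p$-adically uniformized varieties \cite{It1}, \cite{It2}, and complete intersections in toric varieties \cite{Sc} or in abelian varieties \cite{We}. A local version is studied in \cite{HZ}.

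Lefschetz pencils turn the conjecture into a problem about $H^1$ of a curve with coefficients in the cohomology of a family of varieties (see Esnault--Kerz \cite{EK}). For the universal families over modular curves and Shimura curves, this problem can be treated with automorphic forms (see \cite{SaT}).

In this paper, for odd $p$, we solve it for all families of abelian varieties. Let $j:U\to C$ be a dense open subset of a projective smooth curve over $K$, let $A\to U$ be an abelian scheme, and let $\cV$ be the local system of its first cohomology groups. Theorem \ref{main} says that
$$H^i(C_{\bar K},j_*\cV^{\otimes n})$$
satisfies the weight-monodromy conjecture for all $i$ and $n$. In fact only the geometric monodromy of the coefficients has to come from abelian varieties (Theorem \ref{abtype}). We obtain the conjecture for all abelian schemes over projective curves, for the resolved fiber powers of any semistable family of curves, and for threefolds fibered in surfaces with $p_g\le1$.

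As in \cite{KNU}, a Tate elliptic curve is used to move along the Jordan blocks of the monodromy. It reduces the theorem to the vanishing of certain Galois invariant classes. Such a class has a ``value'' at every point of the dual graph of $C$, and this value is a Tate class. We show that its norm is convex along the edges, and that its slopes at a vertex add up to a N\'eron--Tate height. So the norm is subharmonic, hence constant, and this forces the class to vanish.

For this argument the norm must be a real number, not an $\ell$-adic one. The Tate conjecture and the Hodge standard conjecture for abelian varieties over finite fields, which follow from recent work of OpenAI and earlier work of Milne (see \cite{Mi}), concern one fiber at a time. We also need that parallel transport along a component of the special fiber preserves rationality. Transport is a motivated correspondence in the sense of Andr\'e \cite{An1}, \cite{An2}, but in characteristic $p$ the coefficient field of his theory is a priori larger than $\Q$. Theorem \ref{rat} says that it is $\Q$ when $p$ is odd. Two old ideas enter the proof: signs can be extracted from the hard Lefschetz theorem (Bloch--Gieseker \cite{BG}), and the discriminant of a quadratic space can be read off from an isometry (Zassenhaus \cite{Za}).

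We do not prove the weight-monodromy conjecture for all varieties, and we do not treat $p=2$. For a general family, Theorem \ref{rat} gives only a semidefinite norm. It is to make the norm definite that we use abelian varieties.

\section{Weight-monodromy conjecture over a curve}\label{s:WM}

\begin{para}
Throughout, $p$ is odd. Let $k$ be the residue field of $K$, let $q$ be its order, and let $\F=\bar k$. An $\ell$-adic representation of $G_K$ has a monodromy operator $N$ and an action of a lifting $\phi$ of the geometric Frobenius. We call it {\it pure of weight $w$} if the eigenvalues of $\phi$ are Weil numbers and $N^i$ maps the part of weight $w+i$ isomorphically onto the part of weight $w-i$, for all $i\ge0$. Purity is insensitive to finite extensions of $K$. It passes to tensor products, duals, direct summands, and extensions of pure representations of the same weight.

Let $C$, $U$, $A$ and $\cV$ be as in Introduction.
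\end{para}

\begin{thm}\label{main}
For all $i$ and $n\ge 0$, the representation $H^i(C_{\bar K},j_*\cV^{\otimes n})$ is pure of weight $n+i$.
\end{thm}

We will prove the following vanishing, which is of the type predicted in \cite{KNU} Conjecture 1.4. Its proof is completed in \ref{end}.

\begin{prop}\label{van}
Let $\cF=\cV^{\otimes 2r}(r)$. Then $H^1(C_{\bar K},j_*\cF(1))^{G_K}=0$.
\end{prop}

\begin{para}
We deduce Theorem \ref{main} from Proposition \ref{van}. The sheaf $\cV$ is geometrically semisimple (\cite{DeH} 4.2.6). So $H^0$ is a direct summand of a stalk, and stalks are pure by \cite{SGA7} IX. The case of $H^2$ is dual.

Assume that $H=H^1(C_{\bar K},j_*\cV^{\otimes n})$ is not pure of weight $w=n+1$. Its Frobenius eigenvalues are Weil integers by \cite{RZ} and \cite{dJ}. Decompose $H$, graded by the weight, into Jordan blocks of $N$. By Poincar\'e duality some block, say of size $m$, has average weight $w+c$ with $c\geq1$. Let $E$ be a Tate curve, and put $t=m+c-2$ and $r=w+t$. Then $H\otimes H^1(E)^{\otimes t}$ contains a block of size $c$ and average weight $r+c$. Hence $\phi$ has an eigenvalue $\alpha$ of weight $r+1$ on $\Ker N$.

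An $(r+1)$-th root of $q^{r+1}/\alpha$ is a Weil integer of weight one. By Honda \cite{Ho}, after a finite extension of $K$, it occurs in $H^1$ of an abelian variety $B$ with good reduction. After a further extension,
$$H\otimes H^1(E)^{\otimes t}\otimes H^1(B)^{\otimes(r+1)}(r+1)$$
has a non-zero invariant vector. Since $n+t+r+1=2r$, this contradicts Proposition \ref{van} for $A\times E\times B$.
\end{para}

\section{Motivated cycles}\label{s:mot}

\begin{para}
In Sections \ref{s:mot}--\ref{s:rat}, a variety is projective and smooth over $\F$, and $H^i(X)$ means the family $(H^i(X,\Q_\ell))_{\ell\ne p}$. We fix generators of the $\Z_\ell(1)$ and omit Tate twists. A class is {\it algebraic} if it comes, for all $\ell$, from one cycle with rational coefficients. The hard Lefschetz theorem holds, the K\"unneth projectors are algebraic, and the Frobenius polynomials are rational and independent of $\ell$ (\cite{De}, \cite{KM}).

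A class or a correspondence is {\it motivated} if it is obtained from algebraic classes and the inverses of the Lefschetz isomorphisms by sums, products, pullbacks and pushforwards. This is the notion of \cite{An1}, taken for all $\ell$ at once. Let
$$R\subset{\textstyle\prod}_{\ell\neq p}\Q_\ell$$
be the ring of motivated classes on a point. The Lefschetz decomposition is motivated, and so are the inverses of the weak Lefschetz isomorphisms. The characteristic polynomial of a motivated endomorphism has coefficients in $R$.

For $X$ of dimension $d$ with an ample class $L$, we have the Lefschetz form $Q(x,y)=\int xyL^{d-i}$ on $H^i(X)$, $i\le d$, and the primitive part $P^i(X)$. The {\it norm} of a motivated class $\gamma\in P^{2m}(X)$ is $\|\gamma\|^2=(-1)^mQ(\gamma,\gamma)\in R$. The space $P^i(X)\otimes P^j(X')$ is an orthogonal summand of $P^{i+j}(X\times X')$. On it $Q$ is a rational multiple of $Q\otimes Q$, and the multiple is positive if $i$ and $j$ are even.
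\end{para}

\begin{thm}\label{rat}
We have $R=\Q$, and every norm is $\geq 0$.
\end{thm}

The proof is completed in \ref{ratend}. In this section we realize motivated endomorphisms as ratios of Lefschetz operators.

\begin{para}
Let $l_0,l_1,l_2$ be ample $\Q$-classes on a variety $X$. Grade $H^*(X)$ so that the middle degree is $0$. By a {\it Lefschetz module} we mean a motivated graded direct summand $A$ of $H^*(X)$ as a module over $\Q[l_0,l_1,l_2]$. Lefschetz modules have tensor products. Put
$$\lambda(A)=\det(l_0^{-2}l_1l_2\,;\,A^{-2}).$$
By the Lefschetz theorems for a smooth divisor in a multiple of $l_1$, the map $l_1l_2:A^{-2}\to A^2$ has a motivated inverse. Hence $\lambda(A)\in R^\times$. Below, an isomorphism of modules means an isomorphism for each $\ell$, motivated or not. It preserves $\lambda$.

If $w_1,w_2$ are endomorphisms of $V$, let $\bP(V;w_1,w_2)$ be the module which is $V$ in degrees $-1$ and $1$, with $l_0,l_1,l_2$ acting by $1,w_1,w_2$. We omit $V$ if it has rank one.
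\end{para}

\begin{lem}\label{real}
Let $V=P^{n'}(X')$ with $X'$ connected and $n'$ even. Let $S$ be a finite dimensional $\Q$-space of self-adjoint motivated endomorphisms of $V$ which contains $1$. If $w_1,w_2\in S$ are close enough to $1$ in $S\otimes\R$, there are varieties $W$, $W_0$ with triples of ample classes such that
$$H^*(W)\cong\bP(V;w_1,w_2)\oplus A^{\oplus2}\oplus B,\qquad H^*(W_0)\cong\bP(V;1,1)\oplus A_0^{\oplus2}\oplus B_0.$$
All summands are Lefschetz modules, and $B\cong B_0$ up to summands concentrated in degree $0$.
\end{lem}

\begin{pf}
Choose generators $T_1,\dots,T_r$ of $S$ with $\sum T_i=0$.

{\it Step 1.} Let $M$ be a tensor product of lines $\det H^i(X)$, and let $\Delta$ be the bilinear form on $M$ induced by Lefschetz forms. By Cramer's rule, $(L^{d-i})^{-1}\otimes\det(L^{d-i})$ is algebraic. So we can choose $M$, of positive even degree, such that all the forms $Q(T_i\,\cdot,\cdot)\otimes\Delta$ are algebraic. Here the first factor is extended by zero on the non-primitive part.

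For $b\geq\dim X$, substituting $-L$ for the hyperplane class gives an algebraic map $H^i(X\times\bP^b)\to H^i(X)$. It kills the non-primitive part and identifies $P^i(X\times\bP^b)$ with $H^i(X)$. The Lefschetz decomposition of $H^i(X)$ is orthogonal for both Lefschetz forms, and on each piece they differ by a non-zero rational factor. Let $(P_0,h)$ be the product of $X'$ and one $X\times\bP^b$ for each tensor factor of each determinant in $M$. We obtain an even $n>0$ and a motivated orthogonal summand $V'\cong V\otimes M$ of $P^n(P_0)$ with the following property. The form $Q(T_i\,\cdot,\cdot)$ on $V'$, extended by zero on the orthogonal complement, is given by an algebraic class $a_i$ on $P_0\times P_0$. This class is killed by $h$ on either factor.

{\it Step 2.} Let $P=P_0^5$ with the product polarization $H$, and write $\dim P=n+e$. Let $\gamma_i$ be the sum, over the ten pairs of factors, of $a_i$ on that pair times a point on the other three factors. Then $\gamma_i$ has codimension $e$, and $\gamma_iH=\gamma_i\gamma_j=\sum\gamma_i=0$.

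Consider the form $\int xy\gamma_i$ on $P^n(P)$ as an operator, by means of $Q$. On the five copies of $V'$ it is $cT_i\otimes I$, where $c\in\Q^\times$ and $I$ is the adjacency matrix of the complete graph on five vertices. The eigenvalues of $I$ are $4,-1,-1,-1,-1$. For each of the ten pairs, the operator preserves $\bigoplus_{0<j<n}P^j(P_0)\otimes P^{n-j}(P_0)$, and it acts on these ten spaces in the same way. It vanishes on the orthogonal complement of all these. So $P^n(P)$ is the orthogonal sum of one copy of $V'$ with the operators $4cT_i$, of pieces occurring an even number of times, and of a piece on which the operators vanish.

{\it Step 3.} A multiple of $\gamma_i$ is the Chern character of a class $[E]-[\mathcal O(aH)^{\rho}]$ with $E$ a vector bundle. Since $\gamma_iH=0$, twisting gives bundles $E_i$ of a common rank $\rho>n$ with total Segre class $1+m\gamma_i$, for one integer $m\ne0$. Let $\pi:\tilde P\to P$ be the fiber product of the $\bP(E_i)$, with tautological classes $\xi_i$. Let $l_0=\sum\xi_i+bH$ with $b$ large, and let $W\subset\tilde P$ be a smooth complete intersection of dimension $n+1$ of divisors of class $l_0$. Define $W_0$ in the same way from trivial bundles. For a form $F$ of degree $j$ in $H$ and the $\xi_i$, the multinomial formula gives
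$$\pi_*(F\cdot[W])=c_FH^{e-1+j}+\gamma_F.\leqno(1)$$
Here $c_F\in\Q$, $c_H\neq0$, and $\gamma_F=0$ unless $j=1$. Moreover $\gamma_H=0$, and $\gamma_{\xi_i}$ is a fixed non-zero multiple of $\sum_{i'}(\rho-1+e\delta_{ii'})\gamma_{i'}=e\gamma_i$. In particular $\gamma_{l_0}=0$. For $W_0$ we have (1) with the same $c_F$ and without $\gamma_F$.

We have $H^i(W)=\bigoplus_J\xi^JH^{i-2|J|}(P)$ for $i\le n$. By (1), the space $P^n(P)$ is orthogonal to the multiples of $H$ and of the $\xi_i$, for all forms $\int_Wxyl$ with $l$ linear in $H,\xi_i$. So $P^n(P)$ and its dual form a direct summand of $H^*(W)$ over $\Q[H,\xi_i]$. The even part of the complementary summand is determined by pairings in which no $\gamma_i$ appears. The same is true for the submodule of the odd part generated by the degrees $\neq n+1$, because $\int_Pxy\gamma_iH^j=0$ when $\deg x,\deg y<n$. The pairing on this submodule is non-degenerate. Indeed, for $W_0$, its middle piece is the orthogonal complement of $P^{n+1}(P)$ in the ambient cohomology. The rest of the odd part lies in the middle degree. Thus the complementary summands for $W$ and $W_0$ agree up to summands in degree $0$.

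Finally let $l_1$ and $l_2$ be $l_0$ plus small rational combinations of the classes $\xi_i-(c_{\xi_i}/c_H)H$. They are ample on $W$ and on $W_0$. By Step 2 they can be chosen to act on $V'$ by $w_1$ and $w_2$.
\end{pf}

\begin{lem}\label{cheb}
Put $F_m(z,w_1,w_2)=\sum_{j=0}^m(jw_1+(m-j)w_2)z^j$.

$(1)$ For scalars $z,w_1,w_2$, the invariant $\lambda$ of
$$H^*(\bP^{m-1})\otimes\Sym^m\bP(1,z)\otimes\bP(w_1,w_2)$$
is $F_m$ times a non-zero rational multiple of a monomial in $z,w_1,w_2$. Here all $l_i$ are the hyperplane class on $\bP^{m-1}$.

$(2)$ Let $c_0$ and $\varepsilon$ be positive real numbers. There is an $m$ with the following property. For each $\varepsilon'>0$, there is a $g\in\Q[t]$ such that for all rational $c$ near $c_0$,
$$(t^2+c)g(t)=F_m(z(t),w_1(t),w_2(t))$$
for some $z\in\Q[t]$ of degree $1$ within $\varepsilon$ of $1$, and some $w_1,w_2\in\Q[t]$ of degree $\le m$ within $\varepsilon'$ of $1$.
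\end{lem}

\begin{pf}
(1) The module is $\Q[x,y,u]/(x^m,y^{m+1},u^2)$ with $l_1=x+y+w_1u$ and $l_2=x+zy+w_2u$. Put $s(x,y)=\sum_{a<m}(-1)^a(a+1)x^ay^{m-1-a}$, so that $(x+y)^2s(x,y)=0$. If $zw_1w_2\neq0$, each $l_i$ is injective from degree $m-1$ to degree $m$. Its image is the hyperplane orthogonal to $p_i$, where
$$p_1=(x+y-w_1u)s(x,y),\qquad p_2=(x+zy-w_2u)s(x,zy).$$
So $\lambda$ is $\int p_1p_2=\pm F_m$ times a unit on the torus $zw_1w_2\ne0$.

(2) For large $m$, there is a real linear polynomial $z_0$ within $\varepsilon/2$ of $1$ such that $z_0(\sqrt{-c_0})=\exp(2\pi i/(m+1))$. Then $F_m(z_0,1,1)=m\sum_jz_0^j$ is $(t^2+c_0)g_0(t)$ for a real polynomial $g_0$. The coefficients of $w_1$ and $w_2$ in $F_m$ are coprime in $\Q[z]$, since $\sum z^j$ has simple non-zero roots. Take rational $z$ and $g$ close to $z_0$ and $g_0$, and solve for $w_1-1$ and $w_2-1$ by B\'ezout's identity.
\end{pf}

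\begin{prop}\label{unit}
If $\nu$ is a finite sum of norms, then $1+\nu\in R^\times$.
\end{prop}

\begin{pf}
Multiplying by primitive classes on powers of $\bP^1$, we can put the given classes in one degree $n'>0$. On a product, primitive classes from different factors are orthogonal. Taking four copies of each factor to adjust positive rational constants, we find orthogonal motivated classes $\gamma,\gamma'$ in some $V=P^{n'}(X')$ with $\|\gamma\|^2=\nu$ and $\|\gamma'\|^2=1$. The self-adjoint operator $T=Q(\gamma,\cdot)\gamma'+Q(\gamma',\cdot)\gamma$ has eigenvalues $\pm\sqrt\nu,0,\dots,0$.

Take $z,w_1,w_2$ from Lemma \ref{cheb} (2) with $c=c_0=1$. By Lemma \ref{real}, we may choose $\varepsilon$ and then $\varepsilon'$ so that
$$H^*(\bP^{m-1})\otimes\bP(V;1,z(T))^{\otimes m}\otimes\bP(V;w_1(T),w_2(T))$$
is a Lefschetz module. Its $\lambda$ is the product of the corresponding scalar invariants over all $(m+1)$-tuples of eigenvalues of $T$. So $\lambda=\Phi(\nu)$ for a polynomial $\Phi$ over $\Q$. The constant tuple $\sqrt\nu$ and Lemma \ref{cheb} (1) show that $\Phi(-1)=0$. Hence $1+\nu$ divides the unit $\lambda$.
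\end{pf}

\begin{para}\label{null}
Let $\mathfrak m$ be a maximal ideal of $R$. The sums of norms form a semiring which contains the squares. By Proposition \ref{unit} and Artin--Schreier theory, $R/\mathfrak m$ has an ordering in which all norms are $\ge0$.

On the cohomology of even degree, the norms on the primitive pieces define a quadratic form, and hence adjoints $f^\dagger$. For a motivated map $f$ between such spaces, $\|f\|^2=\tr(f^\dagger f)$ is a sum of norms. Call $f$ {\it null} if $\|f\|^2\in\mathfrak m$. By the Cauchy--Schwarz inequality, this means that $\tr(gf)\in\mathfrak m$ for all motivated $g$. So the null maps form a two-sided ideal.
\end{para}

\section{Discriminants}\label{s:disc}

\begin{para}\label{pfaff}
Let $V$ be a motivated summand of the cohomology of even degree of a variety, with a motivated non-degenerate symmetric form $Q$. We say that $V$ has {\it rational discriminant} if $\det V$ has a motivated element $\omega$ with $Q(\omega,\omega)\in\Q^\times$. If two of $V$, $V'$ and $V\oplus V'$ have this property, so does the third. If the inverse of $Q$ is motivated, then $V\oplus V$ has it.

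Suppose that the normalized Frobenius $\phi$ is an isometry of $V$ with rational characteristic polynomial and without the eigenvalues $\pm1$. Then $V$ has rational discriminant. Indeed, the Pfaffian of $\phi-\phi^{-1}$ is a motivated element $\omega$ of $\det V$ with $Q(\omega,\omega)=\det(\phi-\phi^{-1})$.
\end{para}

\begin{prop}\label{disc}
Let $n$ be even. If $X$ has dimension $n$ or $n+1$, then $H^n(X)$ with a Lefschetz form has rational discriminant.
\end{prop}

We prove this in \ref{spec}--\ref{discend}. The idea is to transport a Pfaffian from a general double cover of $X$ to the split double cover.

\begin{para}\label{spec}
Let $\cX\to S$ be a projective morphism to a smooth curve over $\F$, with $\cX$ smooth and with smooth generic fiber $\cX_\eta$. Suppose that a fiber is $X_1\cup X_2$, where $X_1$ and $X_2$ are smooth, possibly disconnected, have multiplicity one, and meet transversally in $X_{12}$. Let $\cG$ be $H^n(\cX_{\bar\eta})$, or its anti-invariant part under an involution preserving $X_1$ and $X_2$.

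Assume that in the Rapoport--Zink spectral sequence of this fiber, $\gr_n\cG$ and $\gr_{n+1}\cG$ are represented isomorphically by motivated orthogonal summands
$$V_0\subset H^n(X_1)\oplus H^n(X_2),\qquad V_1\subset H^{n-1}(X_{12}),$$
and that both components of $V_0$ restrict to zero on $X_{12}$. Poincar\'e duality then gives $\gr\,\cG=V_1^*\oplus V_0\oplus V_1$.
\end{para}

\begin{lem}\label{speclem}
Let $Z$ be a variety with an $\F$-morphism $\cX_\eta^b\to Z$. Then the induced map $H^{nb}(Z)\to\gr_{nb}(\cG^{\otimes b})\subset(V_1^*\oplus V_0\oplus V_1)^{\otimes b}$ is motivated.
\end{lem}

\begin{pf}
Write $h$ for cohomological motives in the triangulated category of motives with rational coefficients. Ayoub's nearby cycle functor $\Psi$ is monoidal and commutes with the $\ell$-adic realizations (\cite{Ay2} Section 10). So with $M=\Psi h(\cX_\eta)$, our map comes from a morphism $h(Z)\to M^{\otimes b}$.

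Put $X_i^\circ=X_i\smallsetminus X_{12}$. The restriction to $X_2$ of the nearby cycles of the unit is the direct image of the unit of $X_2^\circ$ (\cite{Ay1} Section 3.3). This gives a triangle $h_c(X_1^\circ)\to M\to h(X_2^\circ)$. Hence $M$ has an increasing filtration with successive quotients
$$h(X_{12})[-1],\qquad K_0,\qquad h(X_{12})(-1)[-1],$$
where $K_0$ is an extension of $h(X_2)$ by $h(X_1)$. For Chow motives $K,K'$, we have $\Hom(K,K'[i])=0$ when $i>0$ (see \cite{Bo}). So $K_0$ is a Chow motive, and the quotients are $K_{-1}[-1],K_0,K_1[1]$ with Chow motives $K_i$. By the same vanishing, $h(Z)\to M^{\otimes b}$ lifts to the step of index $0$ of the tensor filtration. It therefore induces an algebraic correspondence from $h(Z)$ to $(K_{-1}\oplus K_0\oplus K_1)^{\otimes b}$. The realizations of the $K_i$ form a complex with cohomology $\gr\,H^*(\cX_{\bar\eta})$, and this correspondence takes values in the cocycles of its $b$-th tensor power.

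It remains to give motivated maps from $K_1,K_0,K_{-1}$ to $V_1,V_0,V_1^*$ which kill the coboundaries and induce the given identifications. For $K_1$ take the orthogonal projection, and for $K_{-1}$ take the pairing with $V_1$. Again by the vanishing, $M\to h(X_1^\circ)\oplus h(X_2^\circ)$ is induced, on the step of index $0$, by an algebraic map $K_0\to h(X_1)\oplus h(X_2)$. Compose it with the projection to $V_0$, which kills the Gysin images from $X_{12}$.
\end{pf}

\begin{para}\label{double}
Let $Y$ be connected of even dimension $n\ge2$, with even Euler characteristic. Let $L$ be sufficiently ample, and let $g$ be a section of $L$ with smooth divisor $D$. For a section $f$ of $L^{\otimes 2}$ with smooth divisor, let $\cG_f$ be the anti-invariant cohomology of the double cover $w^2=f$. By Artin vanishing it lies in degree $n$. Let $b$ be its rank, which we may assume to be $>4$.

For general $f$, consider the family $w^2=g^2+s^2f$ over the $s$-line. The fiber at $\infty$ is $w^2=f$. The singular fibers with $s\neq0$ have only ordinary double points, and $B=\{f=g=0\}$ is smooth. Blow up $w=g=s=0$. The fiber at $0$ becomes $X_1\cup X_2$ as in \ref{spec}, where $X_1=Y\sqcup Y$ and $X_2$ is a conic bundle over $D$ which degenerates along $B$. The anti-invariant part of the Rapoport--Zink complex is
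$$H^{*-2}(D)\to H^*(Y)\oplus H^{*-2}(B)\to H^*(D),$$
with Gysin maps and restrictions as differentials, up to non-zero constants. By the Lefschetz theorems, the assumptions of \ref{spec} hold with
$$V_0=P^n(Y)\oplus H^{n-2}(B)_{\van},\qquad V_1=H^{n-1}(D)_{\van}.$$
Here ``van'' denotes the orthogonal complement of the cohomology of $Y$. The form on $V_0$ is the sum of rational multiples of the two cup products. Since $[B]=2L^2$, the Euler characteristic of $B$ is even. Hence $b$ is even.

Let $G\subset O(b)$ be the geometric monodromy group of $\cG_f$ as $f$ varies, for one $\ell$. It is infinite because $V_1\neq0$. The Frobenius trace on $\cG_f$ is $\sum_y\chi(f(y))$, where $\chi$ is the quadratic character. The values of $f$ at any four points are independent, so the mean of the fourth power of this trace is at most $3(\sharp Y(\F_{q'}))^2$ over every sufficiently large finite field $\F_{q'}$. Hence $G$ has at most three independent invariants in $\cG_f^{\otimes4}$, and $G\supset SO(b)$ by Larsen's alternative (\cite{Ka} Section 1). By Chebotarev's theorem, we can choose the general section $f$ so that \ref{pfaff} applies to $\cG_f$. Let $\omega\in\det\cG_f$ be the Pfaffian.

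Let $S$ be the maximal abelian cover of exponent $2$ of the $s$-line which is branched only under the fibers with ordinary double points. On $S$, the local system $\det\cG$ is trivial. After blowing up the ordinary double points of the total space, the family over $S$ is strictly semistable. Let $Z\to S$ be a projective toroidal resolution of its $b$-th fiber power, which is an isomorphism over the smooth fibers, has fibers with smooth components, and is equivariant for $\Gamma=\{\pm1\}\wr S_b$. (This is a combinatorial construction; see \cite{AW}.) Put $m=nb$, so that $\dim Z=m+1$. Let $M$ be the part of $H^m(Z)$ on which the $b$ involutions $\sigma_j$ and the transpositions act by $-1$. Restriction to a fiber $Z_\infty$ over $\infty$ gives $\rho:M\to\det\cG_f$. It is surjective for each $\ell$ by the invariant cycle theorem (\cite{BBD} 6.2.8).
\end{para}

\begin{lem}\label{transport}
There is a motivated $a\in M$ with $\rho(a)=\omega$.
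\end{lem}

\begin{pf}
The numbers $\rho(a)/\omega$ form an ideal of $R$. Assume that it lies in a maximal ideal $\mathfrak m$. Then $\rho$ is null in the sense of \ref{null}.

There is a $\Gamma$-invariant ample class $\eta=\sum_jR_j+\sum_ia_iD_i$ on $Z$, where $R_j$ is the closure of the $j$-th generic ramification divisor and the $D_i$ are all the components of finitely many fibers. Multiplication by $R_j$ kills $M$, because $\sigma_j$ fixes $R_j$ pointwise. The Gysin images of the $H^{m-2}(D_i)$ restrict to zero on $Z_\infty$, so their projections to $M$ do not span $M$. By transposition with respect to the Lefschetz form of $\eta$, the map
$$\theta:M\to{\textstyle\bigoplus}_iH^{m+2}(D_i)\;;\;x\mapsto(\eta x|_{D_i})_i$$
has a non-zero kernel for each $\ell$.

Let $T=\theta^\dagger\theta$. Modulo $\mathfrak m$, its characteristic polynomial is $t^eP(t)$ with $e\ge1$ and $P(0)\ne0$. Lift $P$ to $R[t]$ and put $u=P(T)$. Then $u$ is not null, since $\tr u\equiv eP(0)$. But $T^eu$ is null. As $T$ is self-adjoint, $Tu$ is null, and so $\theta u$ is null.

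Thus the restriction $u_i:M\to H^m(D_i)$ of $u$ is primitive up to a null map. So the trace of the form $\int_{D_i}u(x)u(y)$ on $M$ is congruent to $(-1)^{m/2}\|u_i\|^2$. A fiber $\sum m_iD_i$ is cohomologous to $Z_\infty$, and $\rho$ is null. Hence $\sum m_i\|u_i\|^2\in\mathfrak m$, and every $u_i$ is null. Then $\eta u=\sum a_iD_iu$ is null. Since $\eta$ has a motivated inverse, $u$ is null. This is a contradiction.
\end{pf}

\begin{para}\label{discend}
We complete the proof of Proposition \ref{disc}. The case $n=0$ is trivial. For $n\ge2$, blowing up a point adds to $H^n$ one orthogonal algebraic class of non-zero norm. So we may assume that $X$ is connected and $\dim H^n(X)$ is even.

First let $X=Y$ have dimension $n$. The class $a$ of Lemma \ref{transport} defines a section of $\det\cG$, whose square is the rational constant $Q(\omega,\omega)$. By Lemma \ref{speclem}, its value at $s=0$ is a motivated element of $\det V_1^*\otimes\det V_0\otimes\det V_1=\det V_0$. So $V_0$ has rational discriminant. Adding two copies of $H^{n-2}(Y)$, we see that $H^n(Y)\oplus H^{n-2}(B)$ has rational discriminant. We conclude by induction on $n$.

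Now let $\dim X=n+1$, and let $Y$ be a smooth section of a large even multiple of the polarization. The Euler characteristic of $Y$ is even, so $H^n(Y)_{\van}$ has even rank. Its geometric monodromy group is the full orthogonal group (\cite{De} 4.4, \cite{Ka} Section 2). So we can choose $Y$ such that \ref{pfaff} applies to $H^n(Y)_{\van}$. Since $H^n(Y)=H^n(X)\oplus H^n(Y)_{\van}$, we are done.
\end{para}

\section{Rationality}\label{s:rat}

Let $\Sigma=\Q^\times\cdot(R^\times)^2\subset R^\times$.

\begin{lem}\label{square}
Let $y\in R$. Then $1+\varepsilon y\in\Sigma$ for all small rational $\varepsilon$, and $y^2+c\in\Sigma$ for all rational $c>0$.
\end{lem}

\begin{pf}
For a variety $X$ of dimension $d$, the invariant $\lambda(H^*(X))$ is the ratio of the determinants of two forms on $H^{d-2}(X)$. If $d$ is odd, the forms are alternating, and $\lambda$ is the square of the ratio of the Pfaffians. If $d$ is even, they are Lefschetz forms of smooth ample divisors, and $\lambda\in\Sigma$ by Proposition \ref{disc}.

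So $\lambda$ modulo $\Sigma$ is a homomorphism on the Grothendieck ring of Lefschetz modules, and it kills the subring generated by the varieties and the multiples of $2$. By Lemma \ref{real} with $X'$ a point, this subring contains $\bP(w_1,w_2)$ whenever $w_1,w_2$ are close enough to $1$ in a given finite dimensional subspace of $R$. By the Clebsch--Gordan formula, it then contains $\Sym^m\bP(1,z)$ for such $z$. Since $\lambda(H^*(\bP^1)\otimes\bP(w,w))=w$, we get the first assertion. By Lemma \ref{cheb} (1), we also get $F_m(z,w_1,w_2)\in\Sigma$.

By Lemma \ref{cheb} (2), for every real $c_0>0$ there is a $g$ such that $(y^2+c)g(y)\in\Sigma$ for all rational $c$ near $c_0$. So the class of $y^2+c$ in $R^\times/\Sigma$ extends to a locally constant function on $\R_{>0}$. It is trivial for large $c$, hence for all $c$.
\end{pf}

\begin{lem}[Gabber \cite{Ga}]\label{adele}
$R$ is contained in the ring $\bA^p$ of finite ad\`eles away from $p$.
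\end{lem}

\begin{pf}
We recall why a Lefschetz form on $H^i(X,\Z_\ell)$ modulo torsion is unimodular for almost all $\ell$. We may assume that $\dim X=i+1$. By big monodromy, as in \ref{discend} (for odd $i$, see \cite{De} 4.4.1), we may assume that there is an ample section $Y$ for which Frobenius has no common eigenvalue on $H^i(X)$ and $H^i(Y)_{\van}$. The projector onto $H^i(X)$ is then a rational polynomial in Frobenius, so it is integral for almost all $\ell$. By the weak Lefschetz theorem, $H^i(X,\Z_\ell)$ is saturated in $H^i(Y,\Z_\ell)$. Hence it is an orthogonal summand of a unimodular lattice.
\end{pf}

\begin{para}\label{half}
Let $\mu=\sqrt{-c}$, where $c>0$ is rational and $p$ does not split in $\Q(\mu)$. Let $T$ be the torus of elements of norm one of $\Q(\mu)$. For $y\in R$, put $z(y)=(y+\mu)/(y-\mu)\in T(R)$. We claim:

\medskip

(1) For each $y\in R$, there is a $y'\in R$ with $z(y)\in T(\Q)\,z(y')^2$.

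\medskip

By Lemma \ref{square}, $y^2+c=ru^2$ with $r\in\Q^\times$ and $u\in R^\times$. We have $r>0$ by \ref{null}, and $r$ is a local norm from $\Q(\mu)$ at every $\ell\neq p$. By reciprocity and Hasse's theorem, $r=w\bar w$ for some $w\in\Q(\mu)$. Then $z'=(y+\mu)/(uw)$ lies in $T(R)$, and $z'^2=z(y)\bar w/w$.

Since $T(\Q)$ is dense in the circle, we can choose $\zeta\in T(\Q)$ with $\zeta^2w/\bar w=z(a)$ for a rational $a$ of large absolute value. Then $y-a$ is a unit by Lemma \ref{square}. So $z'^2-\zeta^2$ is a unit, and so is $z'-\zeta$. The element $y'=\mu(z'+\zeta)/(z'-\zeta)$ lies in $R$ and satisfies $z'=\zeta z(y')$. This proves (1).
\end{para}

\begin{para}\label{ratend}
We complete the proof of Theorem \ref{rat}. Let $T_0$ be the maximal compact subgroup of $T(\bA^p)$. Then $T(\Q)T_0$ has finite index in $T(\bA^p)$, and $T(\Q)\cap T_0$ is finite. By Lemma \ref{adele} and iteration of \ref{half} (1), $z(y)$ is a $2^j$-th power in $T(\bA^p)/T(\Q)$ for every $j$. Hence there is an integer $e\geq1$, independent of $y$, such that
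$$z(y)^e=z_0t,$$
where $z_0\in T(\Q)$ and $t$ is a $2^j$-th power in $T_0$ for every $j$. Since $p\ne2$, we can look at the $2$-adic component. There $T_0$ is a pro-$2$ group times a finite group. So after enlarging $e$, we have $t_2=1$ and $z(y_2)^e=z_0$.

Apply this to $ay$ for all $a\in\Q$. We see that $y_2$ is algebraic, and that each conjugate $y_2'$ satisfies $z(ay_2')^e=z(ay_2)^e$ for all $a$. Hence $y_2'=y_2$, and $y_2\in\Q$. Subtracting this number, assume $y_2=0$. Then $z_0=\pm1$, so $z(ay_\ell)^e$ lies in a compact group for all $a\in\Q$. Given $\ell$, choose $\mu$ so that $\ell$ splits in $\Q(\mu)$. If $y_\ell\neq0$, the elements $z(ay_\ell)$ are dense in $T(\Q_\ell)\cong\Q_\ell^\times$, a contradiction. So $y=0$.

Thus $R=\Q$. The inequality follows from \ref{null}.
\end{para}

\section{Rational classes at log points}\label{s:log}

\begin{para}\label{model}
We return to Proposition \ref{van}, with one fixed $\ell$. We may extend $K$, shrink $U$, pass to a finite cover of $C$, and replace $A$ by an abelian scheme which has $A$ as an isogeny factor. By \cite{dJ} 5.8 and 6.5, we may therefore assume the following.

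The curve $C$ has a regular strictly semistable model $\cC$. The points of $C\smallsetminus U$ extend to disjoint sections, whose reductions we call {\it marked points}. The abelian scheme $A$ is the Jacobian of a split semistable curve $\cD\to\cC$ which is smooth over $U$, and its $\ell^2$-torsion is constant. Then $\cV$ has pro-$\ell$ monodromy. It is tame along the boundary of $U$ in $\cC$, with unipotent inertia.

The nodes of the special fiber of $\cC$ and the marked points will be called {\it special points}. We denote the components of the geometric special fiber by $C_v$, and the complement of the special points in $C_v$ by $U_v$. Shrinking $U$, we assume that each $C_v$ has a marked point $e_v$ along whose section $\cD$ is generically smooth. We keep Tate twists only where Frobenius is concerned.
\end{para}

\begin{para}
Let $e$ be a special point. Let $t_1,t_2$ be local equations of the two branches of the boundary, where $t_2=0$ is the section if $e$ is marked. The stalk $\cV_e$ at the log point $e$ carries two commuting monodromy operators $N_1,N_2$ and a Frobenius $\phi$. The weights of $\phi$ give a decomposition
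$$\cV_e=X_e^*\otimes\Q_\ell\;\oplus\; H_e\;\oplus\; X_e\otimes\Q_\ell(-1),$$
and we give the three summands the {\it degrees} $-1,0,1$. Here $X_e$ is the rational first homology of the dual graph of $\cD_e$, and $H_e$ is $H^1$ of the normalization of $\cD_e$.

Let $\psi$ be the cup product on $\cV$. For a quadratic form $Q$ on $X_e$, let $N_Q$ be the operator of degree $-2$ with $\psi(y,N_Qy')=Q(y,y')$. We fix the sign of $\psi$ so that the Picard--Lefschetz formula (\cite{SGA7} IX, XV) reads $N_i=N_{Q_i}$ with
$$Q_i(y)={\textstyle\sum}_\epsilon\,\mathrm{ord}_{t_i}(q_\epsilon)\,y_\epsilon^2.$$
Here $\epsilon$ runs over the nodes of $\cD_e$, and $q_\epsilon$ is the smoothing parameter of $\epsilon$. The form $Q_1+Q_2$ is positive definite.

A {\it rational class} in $\cV_e^{\otimes m}$ is a sum of tensor products, in any order, of elements of $X_e$ and $X_e^*$ and of a motivated class in an even tensor power of $H_e$. A {\it real class} is an element of the tensor product of this $\Q$-space with $\R$. Write $\langle\;,\;\rangle=\psi^{\otimes m}$.

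By a theorem of Andr\'e \cite{An3}, the Tate classes on an abelian variety over $\F$ are spanned over $\Q_\ell$ by motivated classes. (By \cite{Mi} Theorem 3.1 they are even spanned by algebraic classes.) The pairing on Tate classes is non-degenerate, because Frobenius is semisimple. So by Theorem \ref{rat}, the motivated classes in $H_e^{\otimes2j}$ form a $\Q$-structure on the Tate classes, and $\psi^{\otimes2j}$ is positive definite on it. After an unramified extension of $K$, the generalized $q^j$-eigenspace of $\phi$ on $\cF_e$ is the $\Q_\ell$-span of the rational classes of degree $2j$.
\end{para}

\begin{lem}\label{HR}
Let $Q$ be a positive definite real form on $X_e$, let $N=N_Q$, and let $\alpha\ne0$ be a real class of degree $i$ with $N^{i+1}\alpha=0$. Then $\langle\alpha,N^i\alpha\rangle>0$ for $i=0,1,2$.
\end{lem}

\begin{pf}
The operator $N$ and the degree define an action of $SL(2)$. Its Weyl element $w$ acts by $N$ on $X_e$, by $-N^{-1}$ on $X_e^*$, and by $1$ on $H_e$. The form $\psi(\cdot,w\,\cdot)$ is positive definite on $X_e^*\oplus X_e$, so $\langle\cdot,w\,\cdot\rangle$ is positive definite on real classes. Finally $w\alpha=N^i\alpha/i!$.
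\end{pf}

\begin{para}\label{vertex}
Fix $v$. Adjoining the $\ell$-power roots of a prime element of $K$, we get from $\cV$ a lisse sheaf on $U_v$ with a monodromy operator $N_v$ (\cite{De} 1.7.8). We use the same letter for it, and do the same for other tame sheaves. The monodromy filtration $W$ of $\cV$ has graded pieces $X_v^*$, $\cB$, $X_v$ in degrees $-1,0,1$. Here $X_v$ is the first homology of the dual graph of $\cD$ over $U_v$, and $\cB$ is $R^1$ of the normalization $\cD_v\to C_v$ of $\cD|_{C_v}$. The sheaf $\gr_i^W\cF$ is pure of weight $i$, and hence geometrically semisimple.

Let $e\in C_v$ be special, and number the branches so that $C_v$ is $t_1=0$. Then $N_v=N_1$ on $\cV_e$. The local monodromy of $U_v$ at $e$ is $\dot N=N_{\dot Q}$, where $\dot Q=Q_2-Q_1$ if $e$ is a node and $\dot Q=Q_2$ if $e$ is marked. The form $\dot Q$ is positive definite on $\Ker Q_1$. We identify $X_v=X_e/\Ker Q_1$ with the $\dot Q$-orthogonal complement of $\Ker Q_1$. This gives a splitting
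$$\cV_e=X_v^*\oplus\cB_e\oplus X_v$$
of $W$ which is compatible with $\phi$, $\psi$ and the rational classes. In this splitting,
$$\dot N=N'+M_e,$$
where $N'$ acts on $\cB_e$ and $M_e$ maps $X_v$ to $X_v^*$. We say that a class has {\it bidegree} $(i,i')$ if it has $W$-degree $i$ and degree $i+i'$.

Let $I_v$ be the space of sections of $\gr_0^W\cF$ over $U_v$ which are fixed by Frobenius and killed by $N_v$. By the splitting we regard $I_v$ as a subspace of $\cF_e$, for each special $e\in C_v$. Its elements have bidegree $(0,0)$ and are killed by $N_1$ and $N'$.
\end{para}

\begin{prop}\label{inv}
The space $I_v$ has a basis consisting of sections which are rational classes at every special point of $C_v$.
\end{prop}

\begin{pf}
It is enough to prove this for the Tate classes in $H^0(U_v,\cB^{\otimes m})$. After a finite base change and a resolution, we may assume that $\cD_v$ is regular and that its fibers have bipartite dual graphs. Let $Z\to C_v$ be a projective resolution of its $m$-th fiber power which is an isomorphism over the smooth fibers. The map $H^m(Z)\to H^0(U_v,\cB^{\otimes m})$ is surjective. By Lemma \ref{speclem}, its composite with the evaluation at each special point is motivated.

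Let $i$ be the inclusion of the fiber over $e_v$, let $F$ be the class of this fiber, and let $\eta$ be ample on $Z$. Let $\Lambda_c$ be the lowering operator of the $\mathfrak{sl}(2)$ of $\eta+cF$. Following \cite{An2}, we claim that the image of $i^*\Lambda_ci_*$ is the whole space of invariants, for almost all rational $c>0$. By the decomposition theorem \cite{BBD}, $H^*(Z)$ is a sum of groups $H^j(C_v,\mathcal P)$, with $\mathcal P$ perverse and $j=-1,0,1$. Conjugation by $c^{-j/2}$ turns $\eta+cF$ into $\eta_0+F+O(c^{-1/2})$, where $\eta_0$ is the relative Lefschetz operator. The operators $\eta_0$ and $F$ belong to commuting copies of $\mathfrak{sl}(2)$. Hence the value at $c=\infty$ of the rational function $c\,i^*\Lambda_ci_*$ is $i^*F^{-1}i_*$, which is the projector onto the invariants. This proves the claim.

So the image of $H^0(U_v,\cB^{\otimes m})$ in $\bigoplus_e\cB_e^{\otimes m}$ is the image of a motivated map from the cohomology of a product of curves. On that cohomology Frobenius is semisimple, and the Tate classes are spanned by motivated classes.
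\end{pf}

\begin{lem}\label{super}
For $y\in X_v$, we have $\sum_{e\in C_v}\psi(y,M_ey)\le0$.
\end{lem}

\begin{pf}
Each node $\epsilon$ of $\cD$ over $U_v$ gives two sections $\sigma_\epsilon^\pm$ of $\cD_v$, and all these sections are disjoint. Put $Z_y=\sum y_\epsilon(\sigma^+_\epsilon-\sigma^-_\epsilon)$. The number $\psi(y,M_ey)$ is the minimum of $\dot Q$ on the liftings of $y$ to $X_e$. It is a sum of two terms.

The first term comes from the nodes $\epsilon$. The line bundle defined by the divisor of $q_\epsilon$ restricts on $C_v$ to the tensor product of the normal bundles of $\sigma^+_\epsilon$ and $\sigma^-_\epsilon$. So the first terms add up to $Z_y^2$. The second term is the least energy of a flow with boundary $Z_y$ on the dual graph of the fiber of $\cD_v$ at $e$. It equals $\Phi_e\cdot Z_y$, where $\Phi_e$ is the vertical $\Q$-divisor on the regular model which makes $Z_y$ orthogonal to the components of that fiber. The total is $(Z_y+\sum\Phi_e)^2$, which is $\le0$ by the Hodge index theorem.
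\end{pf}

\section{The maximum principle}\label{s:max}

\begin{para}\label{edge}
Let $e\in C_v$ be special. Put $N(x)=N_1+x\dot N$, where $0<x<1$ if $e$ is a node and $0<x<\infty$ if $e$ is marked. Thus $x$ is the coordinate on an edge or a leg of the dual graph of $C$. Each $N(x)$ comes from a positive definite form.

A {\it cocycle} at $e$ is a pair $(\sigma_1,\sigma_2)$ of $\phi$-fixed elements of $\cF_e$ such that $N_1\sigma_2=N_2\sigma_1$. If $e$ is marked, we also require $\sigma_2=0$. Put $\dot\sigma=\sigma_2-\sigma_1$ at a node and $\dot\sigma=0$ at a marked point. Then $\sigma(x)=\sigma_1+x\dot\sigma$ satisfies $N(x)\dot\sigma=\dot N\sigma(x)$.

Assume that the cocycle is rational. There is a unique real class $f(x)$ of degree $2$ such that
$$s(x)=\sigma(x)-N(x)f(x)$$
is killed by $N(x)$. We put $\varphi(x)=\langle s(x),s(x)\rangle$. This is a rational function of $x$.
\end{para}

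\begin{lem}\label{convex}
$(1)$ The function $\varphi$ is convex. If it is affine, then $f$ and $s$ are constant, $\dot\sigma=\dot Nf$, and $N_1s=N_2s=0$.

$(2)$ Suppose that $\sigma_1=s_0+N_1f_0$, with rational $s_0\in I_v$ and rational $f_0$ of degree $2$. Put $a_e=\dot\sigma-\dot Nf_0$. Then $a_e\in W_0\cF_e$ and $\varphi'(0)=2\langle a_e,s_0\rangle$.

$(3)$ If $e$ is marked, then $\varphi$ is non-increasing.
\end{lem}

\begin{pf}
(1) Write $N=N(x)$ and $a=\dot\sigma-\dot Nf$. Then
$$Na=\dot Ns,\qquad s'=a-Nf',\qquad a'=-\dot Nf'.$$
Differentiating $Ns=0$ gives $N^2f'=2Na$. So $a_0=a-\frac12Nf'$ is killed by $N$, and $N^3f'=2\dot NNs=0$. The operators $N$ and $\dot N$ are skew-adjoint. Hence $\varphi'=2\langle a,s\rangle$ and
$$\tfrac12\varphi''=\langle a,a\rangle-2\langle a,Nf'\rangle=\langle a_0,a_0\rangle+\tfrac34\langle f',N^2f'\rangle.$$
By Lemma \ref{HR} this is $\geq0$, and it vanishes only if $a=f'=0$.

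(2) We have $N_1a_e=\dot Ns_0=M_es_0$, which has $W$-degree $-2$. Since $N_1$ is injective in positive $W$-degrees, $a_e=\sum_{i\le0}a_{i,-i}$, where the indices denote the bidegree. Let $g_x$ be the isometry which acts by $x^{i'/2}$ in bidegree $(i,i')$. It conjugates $N(x)$ to $N_1+xM_e+N'$, which comes from a definite form even at $x=0$. Let $\Pi_x$ be the orthogonal projector, in degree $0$, onto the kernel of this operator. It is regular at $x=0$, and $\Pi_0s_0=s_0$. Now $\varphi(x)=\langle\Pi_xb_x,b_x\rangle$ with
$$b_x=g_x(s_0+xa_e)=s_0+xa_{0,0}+O(x^{3/2}).$$
Since $(1-\Pi_x)b_x=O(x)$, we get $\varphi(x)=\langle s_0,s_0\rangle+2x\langle a_e,s_0\rangle+O(x^{3/2})$.

(3) Exchange the roles of $Q_1$ and $Q_2$ in the definition of the bidegree. As $N_2\sigma_1=0$, the components of $\sigma_1$ have bidegrees $(i,-i)$ with $i\le0$. The same conjugation, applied to $N_2+x^{-1}N_1$, shows that $\varphi$ is bounded as $x\to\infty$. A convex function with this property is non-increasing.
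\end{pf}

\begin{para}
We turn to the vertices. Let $\cH$ be a lisse sheaf on $U_v$ with unipotent local monodromy. Suppose that it has an increasing filtration with semisimple graded pieces. Suppose also that at each special point, the filtration is split in such a way that the local monodromy $\dot N$ has no component of degree $-1$. Then the extensions between consecutive graded pieces define a class $\delta\in H^1(C_v,j_*\End(\gr\,\cH)_{-1})$. For semisimple $\cA$, we identify $H^2(C_v,j_*\cA)$ with the invariants of $\cA$. The sign of this identification is chosen once and for all so that the next lemma holds.
\end{para}

\begin{lem}\label{cup}
The composition product $\delta\cdot\delta$ is the sum, over the special points of $C_v$, of the projections to the invariants of the components of degree $-2$ of $\dot N$.
\end{lem}

\begin{pf}
Use the fundamental groupoid of $U_v$ with one tangential base point at each puncture. By the given splittings, its action is $(1+c_1+c_2+\cdots)$ times the action on $\gr\,\cH$, where $c_i$ has degree $-i$. The cocycle $c_1$ vanishes on the inertia groups, so it lifts $\delta$ to $H^1_c$. We have $c_1\cup c_1=-dc_2$. Hence, up to a universal sign, the class of $c_1\cup c_1$ in $H^2_c$ is the coboundary of the restrictions of $c_2$ to the inertia groups. In the coinvariants, these restrictions are the components of degree $-2$ of the operators $\dot N$.
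\end{pf}

\begin{para}
By \ref{vertex}, this applies to $\cH=\cV$. From now on $\delta$ is the class for $\cV$. It has coefficients in the part $\mathfrak u\cong\Hom(X_v,\cB)$ of degree $-1$ of the symplectic Lie algebra of $\gr^W\cV$. The sheaf $\mathfrak u$ acts on $\gr^W\cF$ by skew-adjoint operators which commute with $N_v$. For $s,s'\in I_v$, define
$$\tau_v(s,s')=\langle\delta\cdot N_v^{-1}\delta s,\;s'\rangle,$$
where $N_v^{-1}$ is the inverse of $N_v:\gr_1^W\cF\to\gr_{-1}^W\cF$.
\end{para}

\begin{lem}\label{tau}
The form $\tau_v$ takes rational values on rational sections. If $s$ is rational, then $\tau_v(s,s)\geq0$, and equality implies $\delta s=0$.
\end{lem}

\begin{pf}
Let $J$ be the Jacobian of the generic fiber of $\cD_v$. Then $\mathfrak u$ is the rational Tate module of $J^d$, where $d=\dim X_v$, and $\delta$ is, up to sign, the Kummer class of the point given by the divisors $Z_y$. Put $h=\delta\cup\delta$. This is a Galois invariant element of $\mathfrak u\otimes\mathfrak u(-1)$. By the theorem of Zarhin and Mori (\cite{MB} XII.2.5), $h$ is a matrix over $\End(J)\otimes\Q_\ell$. For $\alpha,\alpha'\in\Hom(J^d,J)$, the number $\psi(\alpha\delta\cup\alpha'\delta)$ is an intersection number on the regular model of $\cD_v$, up to a fixed sign. It is the N\'eron--Tate pairing of the two points. So $h$ is rational, and it is semidefinite for the Rosati involution. Moreover $\alpha h=0$ implies $\alpha\delta=0$. Therefore
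$$h=\kappa\,{\textstyle\sum}_\theta{\textstyle\sum}_i\,\theta(b_i)\otimes\theta(b_i'),$$
where $\kappa=\pm1$, $\theta$ runs over a finite family in $\Hom(J,J^d)\otimes\Q$, and $(b_i)$, $(b_i')$ are bases of $\cB_{e_v}$ with $\psi(b_i,b_j')=\delta_{ij}$. The class $\delta$ has coefficients in $\sum_\theta\theta(\cB)$.

By Lemma \ref{cup}, for $y\in X_v$,
$${\textstyle\sum}_e\psi(y,M_ey)=-\kappa\,{\textstyle\sum}_\theta{\textstyle\sum}_i\,\psi(\theta(b_i)y,\theta(b_i')y).$$
The inner sum is the square of the rational class $\sum_i\theta(b_i)y\otimes b_i'$, which is positive unless $\theta(\cB)y=0$. So Lemma \ref{super} shows that $\kappa=1$ if $h\neq0$.

Put $\zeta(b)=N_v^{-1}\theta(b)s$ and $\zeta_\theta=\sum_i\zeta(b_i)\otimes b_i'$. This is a rational class of degree $1$ at $e_v$, and $N_v^2\zeta_\theta=0$. The tensor $\sum b_i\otimes b_i'$ is antisymmetric, so
$$\tau_v(s,s)=-{\textstyle\sum}_{\theta,i}\langle\zeta(b_i'),N_v\zeta(b_i)\rangle={\textstyle\sum}_{\theta,i}\langle\zeta(b_i),N_v\zeta(b_i')\rangle={\textstyle\sum}_\theta\langle\zeta_\theta,N_v\zeta_\theta\rangle.$$
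The same computation with two sections gives the rationality. By Lemma \ref{HR} the sum is $\geq0$. It vanishes only if $\theta(\cB)s=0$ for all $\theta$, and then $\delta s=0$.
\end{pf}

\begin{para}\label{system}
A {\it harmonic system} consists of an element $s_v\in I_v$ for each $v$ and a cocycle at each special point, satisfying the following conditions (i) and (ii).

\medskip

(i) For each special $e\in C_v$, we have $\sigma_1=s_v+N_1f_0$ for some $\phi$-fixed $f_0\in\cF_e(1)$.

(ii) With $a_e=\dot\sigma-\dot Nf_0$, we have $\sum_{e\in C_v}\langle a_e,s'\rangle=\tau_v(s_v,s')$ for all $v$ and all $s'\in I_v$.

\medskip

\noindent The number $\langle a_e,s'\rangle$ does not depend on the choice of $f_0$, because $\dot Ns'=M_es'$ lies in the image of $N_1$.
\end{para}

\begin{prop}\label{max}
In a harmonic system, $\delta s_v=0$ for all $v$. Moreover, for each special $e\in C_v$, there is a $\phi$-fixed $f\in\cF_e(1)$ such that $\dot\sigma=\dot Nf$ and $N_1(\sigma_1-N_1f)=0$.
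\end{prop}

\begin{pf}
By Proposition \ref{inv} and Lemma \ref{tau}, the harmonic systems are the solutions of a system of rational linear equations. The conclusion is linear too. So we may assume that the system is rational. By Lemma \ref{convex} (2) and condition (ii),
$${\textstyle\sum}_v{\textstyle\sum}_{e\in C_v}\,\varphi'_{v,e}(0)=2\,{\textstyle\sum}_v\,\tau_v(s_v,s_v)\ge0.$$
A node occurs twice on the left and contributes $\varphi'(0)-\varphi'(1)\le0$. A marked point contributes $\varphi'(0)\le0$. So all terms on both sides vanish, and every $\varphi$ is affine. Apply Lemma \ref{convex} (1) and Lemma \ref{tau}.
\end{pf}

\begin{para}\label{class}
Now let $\xi\in H^1(C_{\bar K},j_*\cF(1))^{G_K}$. We may assume that $U$ has a $K$-point. Since $H^0(U_{\bar K},\cF(1))$ is a direct summand of the stalk at this point, the Hochschild--Serre obstruction vanishes. So $\xi$ comes from an extension
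$$0\to\cF(1)\to\cE\to\Q_\ell\to0$$
on $U$. It has pro-$\ell$ monodromy, so it is tame on $\cC$. We attach a harmonic system to it.

At a special point $e$, call an element of $\cE_e$ a {\it lifting} if it maps to $1$ and lies in the generalized $1$-eigenspace of $\phi$. Choose a lifting $\mathbf e$ and put $\sigma_i=N_i\mathbf e$. If $e$ is marked, we can choose it with $N_2\mathbf e=0$, because $\xi$ comes from $j_*$. This defines the cocycles.

On $U_v$, the image of $1$ under $N_v$ is a Frobenius invariant section of $\cF/N_v\cF$. This sheaf has weights $\geq0$, and its part of weight $0$ is the kernel of $N_v$ on $\gr_0^W\cF$. So we get $s_v\in I_v$, and (i) holds.

It follows that $\cE'=\Ker(N_v^2|\cE)$ surjects onto $\Q_\ell$. Its kernel $\cK$ is contained in $(W_1\cF)(1)$. Let $\cH=\cE'+(W_1\cF)(1)$, filtered by weights. Its top three graded pieces are $\Q_\ell$, $(\gr_1^W\cF)(1)$ and $(\gr_0^W\cF)(1)$. At a special point, split the filtration by \ref{vertex} and by the lifting $\mathbf e-f_0\in\cE'_e$. The operator $\dot N$ sends this lifting to $a_e$. As in Lemma \ref{convex} (2), $a_e\in W_0\cF_e$. So $\dot N$ has no component of degree $-1$, and Lemma \ref{cup} applies. Let $\beta$ be the class of the extension between the top two graded pieces. The filtered map $N_v:\cH\to W_0\cF$ sends $1$ to $s_v$, so
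$$N_v\beta=\delta s_v.\leqno(1)$$
Lemma \ref{cup} now gives $\sum_e\langle a_e,s'\rangle=\langle\delta\cdot\beta,s'\rangle=\tau_v(s_v,s')$. This is (ii).
\end{para}

\begin{para}\label{end}
We complete the proof of Proposition \ref{van}, and hence of Theorem \ref{main}.

By Proposition \ref{max} and \ref{class} (1), we have $\beta=0$ for each $v$. Also, at each special point of $C_v$, the lifting $\mathbf e-f$ lies in $\cE'_e$ and is killed by $\dot N$. So the class of $\cE'$ in $H^1(U_v,\cK)$ comes from an element of weight $0$ of $H^1_c(U_v,\cK)$. The sheaf $\cK$ has weights $\le-1$. By \cite{De} 3.3.4, the part of weight $0$ of $H^1_c(U_v,\cK)$ injects into $H^1(C_v,j_*(\gr_1^W\cF)(1))$, and there our element becomes $\beta=0$. Hence $\cE'$ splits over $U_v$. Projecting to the generalized $1$-eigenspace of Frobenius, we get a section $\mathbf e_v$ of $\cE'$ over $U_v$ which is a lifting at each special point.

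Let $e$ be a node on $C_v$ and $C_{v'}$. Both $\mathbf e_v$ and $\mathbf e_{v'}$ are killed by $\dot N$, and hence by $N(1/2)^2$. Their difference has degree $2$ in $\cF_e$, where $N(1/2)^2$ is injective. So they are equal. The sheaf of nearby cycles $R^0\Psi(j_*\cE)$ is $\cE$ on each $U_v$, and its stalk at a special point is $\Ker\dot N$. Thus the $\mathbf e_v$ glue to a global section of it. By proper base change, $\cE$ splits over $U_{\bar K}$. Therefore $\xi=0$.
\end{para}

\section{Examples}\label{s:Ex}

\begin{para}
We say that a lisse sheaf on $U$ has {\it monodromy of abelian type} if, on some finite cover of a dense open subset of $U_{\bar K}$, it is a direct summand of a finite sum of sheaves $\cV^{\otimes n}$ coming from an abelian scheme.

Through an isomorphism $\bar K\cong\C$, this is a condition on the topological monodromy. It holds for $R^m$ of a projective smooth family in each of the following cases: the monodromy is finite; the Hodge structures have level $\le1$, by intermediate Jacobians; or they are Tate twists of Hodge structures of weight $2$ with $h^{2,0}=1$, by the Kuga--Satake construction in families \cite{DeK}.
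\end{para}

\begin{thm}\label{abtype}
Let $\cG$ be a lisse sheaf on $U$ with monodromy of abelian type. Suppose that its stalk at one closed point is pure of weight $w$. Then $H^i(C_{\bar K},j_*\cG)$ is pure of weight $w+i$.
\end{thm}

\begin{pf}
We may extend $K$ and pass to the cover. Purity of the stalk is an open condition for the $p$-adic topology, since the mod $\ell^2$ monodromy is locally trivial and pro-$\ell$ covers of a disc are geometrically trivial. So we may assume that the given point lies in the open set where $\cV$ is defined.

Let $M_n$ be the space of geometric homomorphisms $\cV^{\otimes n}\to\cG$. It is a direct summand of the stalk of $(\cV^{\otimes n})^*\otimes\cG$, so it is pure of weight $w-n$. Coevaluation, projection onto the invariants, and evaluation give maps
$$\cG\to{\textstyle\bigoplus}_n\,\cV^{\otimes n}\otimes M_n\to\cG$$
over $K$, where $n$ runs over a large finite set. The composite is a positive rational scalar on each geometric isotypic component. So $\cG$ is a direct summand of the middle term, and Theorem \ref{main} applies.
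\end{pf}

\begin{thm}\label{total}
Let $f:V\to C$ be a surjective morphism from a projective smooth variety to a curve over $K$. Assume the following {\rm (i)} and {\rm (ii)}.

{\rm (i)} All $R^mf_*\Q_\ell$ have monodromy of abelian type on the open set where $f$ is smooth.

{\rm (ii)} The weight-monodromy conjecture holds for one smooth fiber and for resolutions of the components of the singular fibers.

Then the weight-monodromy conjecture holds for $V$.
\end{thm}

\begin{pf}
Let $U$ be the complement of the points under the fibers in (ii). By the decomposition theorem, the image of $H^m(V_{\bar K})$ in the cohomology of $f^{-1}(U)$ is an extension of $H^0(C_{\bar K},j_*R^m)$ by $H^1(C_{\bar K},j_*R^{m-1})$. It is pure of weight $m$ by Theorem \ref{abtype}. The kernel is the image of the Gysin map from the varieties in (ii) (\cite{DeH} 8.2.8). By the semisimplicity of Andr\'e's motives in characteristic zero \cite{An1}, it is isomorphic to a direct summand of the source of this map. So it is pure of weight $m$ too.
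\end{pf}

\begin{para}
Thus, for odd $p$, the weight-monodromy conjecture holds in all degrees for the following varieties.

(1) Every abelian scheme over a projective smooth curve.

(2) Every projective toroidal resolution of a fiber power $S\times_C\cdots\times_CS$, where $S\to C$ is any semistable family of curves with smooth generic fiber. The components of the singular fibers are stratified by torus torsors over products of open curves. So by \cite{An1}, their cohomology groups are direct summands of sums of Tate twists of those of products of curves, and (ii) holds.

(3) Every projective smooth threefold fibered over a curve in surfaces with $p_g\le1$. Here (ii) holds by \cite{RZ} and \cite{dJ}.

(4) Every fiber power of a projective smooth family, over a projective curve, of surfaces with $p_g\le1$.
\end{para}

\end{document}
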